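# Puig's question on vertices of simple modules: counterexamples and the exact obstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Puig asked whether, in odd characteristic $p$, the order of a defect group of a block is bounded in terms of the order of a vertex of any one of its simple modules. We show that the answer is no for every odd $p$. If $p\mid q-1$, the principal block of $\mathrm{PSL}_p(q)$ has a simple module with vertex $C_p\times C_p$, and we determine its source. We then prove that for $p\ge7$ these groups are the only obstruction: a class of finite groups closed under subgroups and quotients admits such a bound if and only if $(q-1)_p$ is bounded for the groups $\mathrm{PSL}_p(q)$ in the class.

## 1. Introduction

Throughout, $p$ is an odd prime, $k$ is an algebraically closed field of characteristic $p$, and $n_p$ is the $p$-part of $n$.

A vertex $Q$ of a simple $kG$-module lies in a defect group $D$ of its block. A basic problem is how much smaller than $D$ it can be.

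> **Puig's question** ([Z]; see [DM, §1.2]). For odd $p$, is $|D|$ bounded in terms of $|Q|$?

The following was known.

* $Q=D$ if $Q$ is cyclic (Erdmann [E1]) or if $D$ is abelian (Knörr [Kn]).
* Zhang [Z] reduced the question to quasi-simple groups.
* Danz and Müller [DM] gave explicit bounds for symmetric and alternating groups, their double covers, and Weyl groups of types $B$ and $D$.
* A positive answer, together with Puig's finiteness conjecture on source algebras, would imply Feit's conjecture that simple modules with a given vertex have only finitely many possible sources [DM].
* For $p=2$ the answer is negative, because of $\mathrm{PSL}_2(q)$ [E2].

Danz and Müller record that no counterexample seemed to be known for odd $p$, and I know of none in the later literature.

Our starting point is the theorem, completed by Danz and Giannelli [DG], that for $p\mid n$ the simple $k\mathfrak S_n$-modules labelled by hook partitions have Sylow vertices. The hook $(1^p)$ labels no simple module of $\mathfrak S_p$, but for $p\mid q-1$ it labels a cuspidal simple module of $\mathrm{GL}_p(q)$ [J]. That module behaves in the opposite way.

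**Theorem A.** *Let $q$ be a prime power with $(q-1)_p=p^a>1$, and let $G=\mathrm{PSL}_p(q)$. The principal block of $kG$, whose defect groups have order $p^{a(p-1)}$, contains a simple module $M$ of dimension $\frac1p\prod_{i=1}^{p-1}(q^i-1)$ with the following properties.*

1. *$M$ has a vertex $E\cong C_p\times C_p$.*
2. *Under a suitable identification of $E$ with the additive group of $\mathbb F_{p^2}\subset k$, a source of $M$ is the $p$-dimensional module*
$$kE/(x),\qquad x=\sum_{u^{p+1}=1}u^{-1}[u],$$
*where $[u]\in E$ is the group element corresponding to $u$.*

By Dirichlet's theorem $a$ can be arbitrarily large. So **Puig's question has a negative answer for every odd prime**. By [E1], the vertex order $p^2$ is the smallest possible for such a family. The source does not depend on $q$, so these modules still behave as Feit's conjecture predicts.

To state the converse, write a simple group of Lie type in characteristic $\ne p$ as $S=\mathbf G^F/Z(\mathbf G^F)$, with $\mathbf G$ simple and simply connected. Let $\delta\in\{1,2,3\}$ be least such that $F^\delta$ is a split Frobenius map, say over $\mathbb F_{q_0}$. Define the *level* of $S$ by
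$$\operatorname{lev}(S)=(q_0^{\,p-1}-1)_p .$$
For the finitely many groups with several such descriptions, fix one. Call $S$ *critical* in the following cases:

* $S=\mathrm{PSL}_p(q)$ with $p\mid q-1$, in which case $\operatorname{lev}(S)=(q-1)_p$;
* $p$ is bad for $\mathbf G$, or $p=\delta$. This happens only for exceptional groups and $p\le5$.

For a finite group $G$, let $\Lambda(G)$ be the largest level of a critical section (quotient of a subgroup) of $G$. Put $\Lambda(G)=1$ if there is none.

**Theorem B.** *For each odd prime $p$ there is a function $f$ with the following property. If $G$ is any finite group, and a simple $kG$-module with vertex $Q$ lies in a block with defect group $D$, then $|D|\le f(|Q|,\Lambda(G))$.*

The two theorems together give a complete answer for $p\geq 7$.

**Corollary C.** *Let $p\ge7$, and let $\mathcal X$ be a class of finite groups closed under subgroups and quotients. Puig's question has a positive answer on $\mathcal X$ if and only if the numbers $(q-1)_p$ with $\mathrm{PSL}_p(q)\in\mathcal X$ are bounded.*

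Theorem B uses the classification of finite simple groups, whereas Theorem A does not. For $p=3,5$ I do not determine whether the critical exceptional groups give further obstructions.

## 2. Standard facts

For (F1), (F3) and (F4), see [NT, Chapters 4 and 5] and [L, Chapter 6].

**(F1)** Let $M$ be a direct sum of $kG$-modules with vertices of order at most $u$, and let $H\le G$. The indecomposable summands of $M|_H$ have vertices of order at most $u$. Hence every non-zero direct summand $Y$ of $M|_H$ satisfies $|H|_p\le u\,(\dim Y)_p$.

**(F2)** (Knörr [Kn].) If $Q$ is a vertex of a simple module, its block has a defect group $D$ with $C_D(Q)\le Q\le D$. We always choose $D$ in this way. In particular, $Z(D)\le Q$.

**(F3)** Suppose a block with defect group $D$ covers a block $b$ of $N\trianglelefteq G$. Then $D\cap N$ is a defect group of a conjugate of $b$. If $Z\le Z(G)$, inflating a simple module from $G/Z$ to $G$ multiplies the orders of its vertex and of the defect group of its block by $|Z|_p$.

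**(F4)** If $D$ is a defect group of a block of $G$ and $DC_G(D)\le K\le G$, then $D$ is a defect group of a block of $K$. Hence $O_p(K)\le D$.

We also use rank varieties [B1, Chapter 5]. Let $E\cong C_p\times C_p$, and let $J$ be the radical of $kE$, so that $J/J^2\cong k\otimes_{\mathbb F_p}E$. For a $kE$-module $X$, let $\mathcal V(X)\subseteq\mathbb P(J/J^2)\cong\mathbb P^1$ be the set of classes of those $y\in J\setminus J^2$ for which $X$ is not free over $k[y]/(y^p)$. This condition depends only on the class of $y$. The $\mathbb F_p$-rational points correspond to the subgroups of order $p$.

**(V1)** $\mathcal V(X)$ is closed and is compatible with automorphisms of $E$. It is empty if and only if $X$ is projective.

**(V2)** If $\mathcal V(X)\cap \mathcal V(Y)=\emptyset$, every $kE$-map $X\to Y$ factors through a projective module.

**(V3)** Suppose $E$ is a normal Sylow subgroup of $H$, and $X$ is an indecomposable $kH$-module with $\mathcal V(X)$ finite and non-empty. Then $\mathcal V(X)$ is a single $H$-orbit. Indeed, $\mathcal V(X)/H$ is homeomorphic to the projective support variety of $X$ [AS], which is connected [C].

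## 3. Proof of Theorem A

### 3.1 The module

Let $U\le \mathrm{GL}_p(q)$ be the upper unitriangular group, and let $\psi$ be a non-degenerate linear character of $U$. Let $P_n\le\mathrm{GL}_n(q)$ consist of the matrices with last row $(0,\dots,0,1)$.

By Green and Gelfand [Gr, Gel], each complex character $\theta$ of $\mathbb F_{q^p}^\times$ with $\theta^q\neq\theta$ gives an irreducible character $\chi_\theta=\chi_{\theta^q}$ of $\mathrm{GL}_p(q)$ with these properties:

* It is cuspidal: unipotent radicals of proper parabolic subgroups have no non-zero fixed vectors.
* Scalar matrices act through $\theta$.
* $\chi_\theta\cdot(\omega\circ\det)=\chi_{\theta\cdot(\omega\circ \mathrm{Norm})}$ for each character $\omega$ of $\mathbb F_q^\times$.
* Its restriction to $P_p$ is $\operatorname{Ind}_U^{P_p}\psi$. In particular, $\chi_\theta(1)=\prod_{i=1}^{p-1}(q^i-1)$.

Since $(q^p-1)_p=p^{a+1}$, we can choose $\theta$ of order $p^{a+1}$, and then $\theta^q\ne\theta$. Let $\widetilde M$ be a reduction modulo $p$ of $\chi_\theta$.

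The module $\operatorname{Ind}_U^{P_p}\psi$ is simple also over $k$. This follows from Clifford theory by induction on $n$, because $P_n=\mathbb F_q^{n-1}\rtimes\mathrm{GL}_{n-1}(q)$ and the stabiliser of the relevant character of $\mathbb F_q^{n-1}$ is $\mathbb F_q^{n-1}\rtimes P_{n-1}$. Hence $\widetilde M$ is simple and $\widetilde M|_{P_p}\cong\operatorname{Ind}_U^{P_p}\psi$. This restriction is projective, since $U$ is a $p'$-group.

As $\theta$ has $p$-power order, $\widetilde M$ is a module for $\mathrm{PGL}_p(q)$. The group $P_p$ embeds in $\mathrm{PGL}_p(q)$, and its image contains the image of the diagonal group. Therefore:

$$\widetilde M\text{ is projective over the image of any subgroup that is diagonalisable over }\mathbb F_q. \tag{1}$$

The character $\theta^{q-1}$ has order $p$, so it equals $\omega\circ\mathrm{Norm}$ for some $\omega$ of order $p$. Thus $\chi_\theta\cdot(\omega\circ\det)=\chi_\theta$. So $\chi_\theta$ is reducible on $\ker(\omega\circ\det)=\mathbb F_q^\times\,\mathrm{SL}_p(q)$.

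Since $G$ has index $p$ in $\mathrm{PGL}_p(q)$, Clifford theory shows that $\widetilde M|_G$ is a direct sum of $p$ conjugate simple modules. Let $M$ be one of them. It has the stated dimension, and
$$(\dim M)_p=p^{a(p-1)-1}<p^{a(p-1)}=|G|_p.$$
So $M$ is not projective.

### 3.2 The subgroup $E$

Let $g\in\mathrm{SL}_p(q)$ be such that $g^p$ is a scalar $c$. If $c$ were not a $p$-th power in $\mathbb F_q$, then $X^p-c$ would be irreducible and would be the characteristic polynomial of $g$. That gives $c=\det g=1$, a contradiction. So $g$ is diagonalisable over $\mathbb F_q$, and (1) gives:

$$M\text{ is projective over every subgroup of }G\text{ of order }p. \tag{2}$$

By Chouinard's theorem [B1, §5.2], $M$ is non-projective over some elementary abelian $p$-subgroup $E\le G$. If the preimage of $E$ in $\mathrm{SL}_p(q)$ were abelian, it would be simultaneously diagonalisable, contrary to (1). So the preimage contains elements $g,h$ whose commutator is a scalar of order $p$.

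Then $h$ permutes the eigenspaces of $g$ in a cycle of length $p$. These eigenspaces are therefore lines, and only scalars commute with both $g$ and $h$. Taking commutators with $g$ and $h$ thus embeds $C_G(\langle\bar g,\bar h\rangle)$ in $Z(\mathrm{SL}_p(q))^2\cong C_p\times C_p$. Hence
$$E=\langle \bar g,\bar h\rangle=C_G(E)\cong C_p\times C_p .$$
The commutator is a non-degenerate alternating form on $E$, so $N_G(E)/E\le\mathrm{SL}(E)$.

### 3.3 The vertex

The idea of inducing from the stabiliser of a point of the variety is due to Benson [B2]. We prove the case needed here.

By (2) and (V1), $\mathcal V(M)$ is finite, is non-empty, and has no rational points. Fix $\xi\in\mathcal V(M)$, and let $H$ be its stabiliser in $N_G(E)$.

Let $\nu$ be the character by which $H$ acts on the line $\xi\subset k\otimes E$. The Frobenius conjugate $\xi'$ of $\xi$ is a different line, and $H$ acts on it by $\nu^p$. So $\nu$ is faithful on $H/E$, and $\nu^{p+1}=\det=1$. Thus
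$$H=E\rtimes T,\qquad T\text{ cyclic of order }t,\qquad t\mid p+1 .$$

By (V3), $M|_H=W\oplus W'$, where $W\ne0$, every indecomposable summand of $W$ has variety $\{\xi\}$, and $\xi\notin\mathcal V(W')$. An indecomposable $kH$-module restricts to $E$ as a sum of conjugates of one indecomposable module. Hence $W|_E$ has no free summand.

Mackey's formula gives $(\operatorname{Ind}_H^GW)|_E=W\oplus X$. Here $X$ is a sum of modules $\operatorname{Ind}_{E\cap{}^gE}^E({}^gW)$ with $g\notin H$.

* If $g\notin N_G(E)$, this term is projective by (2).
* If $g\in N_G(E)\setminus H$, its variety is $\{g\xi\}$, and $g\xi\neq\xi$.

So $\xi\notin\mathcal V(X)$.

The projection $\pi:M\to W$ and the inclusion $\iota:W\to M$ give, by adjunction, $kG$-maps
$$M\xrightarrow{\ \alpha\ }\operatorname{Ind}_H^GW\xrightarrow{\ \beta\ }M .$$
The composite $\pi\beta\alpha\iota$ is $\mathrm{id}_W$ plus a $kE$-map that factors through $X$. By (V2) the latter factors through a projective module, whereas $\mathrm{id}_W$ does not. Hence $\beta\alpha\ne0$. Since $M$ is simple, $\beta\alpha$ is an isomorphism, and
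$$\operatorname{Ind}_H^GW\cong M\oplus Y \tag{3}$$
for some $kG$-module $Y$.

So $M$ is relatively $E$-projective. It is not projective, so by (2) it is not projective relative to a proper subgroup of $E$. **Thus $E$ is a vertex of $M$.**

We also need that $Y$ is projective. Restricting (3) to $E$ and cancelling $W$ shows that $Y|_E$ is a summand of $X$. Thus $\mathcal V(Y)$ is an $N_G(E)$-stable subset of the orbit $N_G(E)\xi$ that omits $\xi$, so it is empty. Since $Y$ is relatively $E$-projective and is projective over $E$, it is projective.

### 3.4 A gap in Tate cohomology

The Solomon–Tits theorem gives an exact sequence
$$0\to\mathrm{St}\to \mathcal C_{p-2}\to\dots\to \mathcal C_0\to k\to0 .$$
Each $\mathcal C_i$ is a direct sum of modules $k[G/P]$ with $P$ a proper parabolic subgroup, and $\mathrm{St}|_U\cong kU$.

The unipotent radical of such a $P$ is a normal $p'$-subgroup with no non-zero fixed vectors on $M$. So $\operatorname{Ext}^*_G(k[G/P],M)=H^*(P,M)=0$. Dimension shifting gives
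$$H^i(G,M)=0\quad(0\le i\le p-2),\qquad H^{p-1}(G,M)\cong\operatorname{Hom}_G(\mathrm{St},M).$$

The character $\psi$ occurs in $\widetilde M|_U$. Diagonal matrices normalise $U$ and permute the summands of $\widetilde M|_G$ transitively. So $M|_U$ contains a linear character. That character occurs only once in $\mathrm{St}|_U$, so $M$ is a composition factor of $\mathrm{St}$ at most once.

The vanishing argument applies equally to $M^*$. By Tate duality we obtain
$$\hat H^i(G,M)=0\quad\text{for }-(p-1)\le i\le p-2,\qquad \dim H^{p-1}(G,M)\le1. \tag{4}$$

### 3.5 The source and the block

Say that a vector has *weight* $c\in\mathbb Z/t$ if $T$ acts on it by $\nu^c$. Choose $x,y\in J$ of weights $1$ and $-1$ representing $\xi$ and $\xi'$. Then $kE=k[x,y]/(x^p,y^p)$, and $W$ is free over $k[y]/(y^p)$. Put
$$A=kH/(y)=k[x]/(x^p)\rtimes T,\qquad V=\ker(y|_W)=y^{p-1}W .$$
The algebra $A$ is self-injective, and $V$ is a non-zero $A$-module. Since $W|_E$ has no free summand, $x^{p-1}V=0$.

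A complete injective resolution of $W$ over $kH$ splits over $k[y]/(y^p)$. Applying $\operatorname{Hom}_{kH}(A,-)=\ker y$ therefore gives a complete injective resolution of $V$ over $A$. Together with (3), this yields
$$\hat H^i(G,M)\cong\hat H^i(H,W)\cong\widehat{\operatorname{Ext}}{}^i_A(k,V)\qquad(i\in\mathbb Z).$$

The complete resolution of $k$ over $A$ has one generator in each degree. Its weight is $jp$ in degree $2j$ and $jp+1$ in degree $2j+1$. The differentials are alternately $x$ and $x^{p-1}$. Since $p\equiv-1\pmod t$, we get, with subscripts denoting weight spaces,
$$\hat H^{2j}(G,M)\cong(\ker x|_V)_{-j},\qquad \hat H^{2j+1}(G,M)\cong(V/xV)_{1-j}. \tag{5}$$

The module $V$ is a direct sum of uniserial modules. Consider a summand of length $l$ whose socle has weight $s$. Then $1\le l\le p-1$, and its head has weight $s-l+1$. By (5), it contributes one dimension to $\hat H^{2j}$ when $j\equiv-s \pmod t$, and one to $\hat H^{2j+1}$ when $j\equiv l-s\pmod t$.

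Put $m=(p-1)/2$. By (4), both $-s$ and $l-s$ avoid the $p-1$ consecutive integers $-m,\dots,m-1$ modulo $t$. This forces $t\ge p$, so $t=p+1$. It then forces
$$-s,\ l-s\in\{m,m+1\}\pmod{p+1}.$$
As $1\le l\le p-1$, we conclude that $l=1$ and $-s\equiv m$.

Every summand of $V$ therefore contributes to $H^{p-1}(G,M)$. By (4) there is exactly one summand. Hence
$$\dim V=1,\qquad \dim W=p,\qquad H^{p-1}(G,M)\cong k .$$
The last isomorphism shows that $M$ lies in the principal block.

Now $W$ has a basis $w,yw,\dots,y^{p-1}w$ with weights $c,c-1,\dots,c-p+1$, for some $c$. The weight $c+1$ does not occur, so $xw=0$. Thus $W|_E\cong kE/(x)$. This module is indecomposable, and by (3) it is a source of $M$.

Finally, identify $E$ with $\mathbb F_{p^2}$ so that $h\in T$ acts as multiplication by $\nu(h)$. The element $\sum_{u^{p+1}=1}u^{-1}[u]$ lies in $J$ and has weight $1$. It is not in $J^2$, because the linear map $[u]\mapsto u$ kills $J^2$ and sends it to $p+1=1$. Since the weights $1$ and $-1$ are distinct, it represents $\xi$ and may be taken as $x$. This proves Theorem A. ∎

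## 4. The groups $\mathrm{SU}_p(q)$ are not an obstruction

For $p\mid q+1$, the Sylow $p$-subgroups of $\mathrm{SU}_p(q)$ have small self-centralising subgroups, just as in the linear case. So (F2) is not enough here.

**Proposition 1.** *Let $(q+1)_p=p^a>1$ and $L=\mathrm{SU}_p(q)$. Let $V$ be a simple $kL$-module with vertex $R$, in a block whose defect group $\Delta$ is not central. Then $|R|\ge p^a$.*

Put $\widetilde L=\mathrm{GU}_p(q)$. Call an irreducible Brauer character *unipotent* if it lies in a unipotent block. We use the following known facts. For Deligne–Lusztig characters $R_T(\eta)$ and the Gelfand–Graev character, see [DiM].

**(U1)** [FS] Each block of $\widetilde L$ is attached to a semisimple $p'$-element $s$, and its defect groups are conjugate into $C_{\widetilde L}(s)$. If $s$ is central, the block is the twist of a unipotent block by a linear character of $\widetilde L/L$.

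**(U2)** [FS, GH] The restrictions $\rho^\circ$ of the unipotent characters to $p$-regular elements form a basis of the span of the unipotent Brauer characters. Each unipotent character is a rational combination of the $R_T(1)$.

**(U3)** [Ka, Ge] For each partition $\lambda=(1^{m_1}2^{m_2}\cdots)$ of $p$ there is a generalised Gelfand–Graev character $\Gamma_\lambda$. It is induced from a unipotent subgroup, so it is projective. These characters have the following properties.

* The matrix of multiplicities of the unipotent characters in the $\Gamma_\lambda$ is square and unitriangular, for suitable orderings.
* There is a linear character $\psi_\lambda$ of a unipotent subgroup such that $\operatorname{Ind}\psi_\lambda$ is a power of $q$ times $\Gamma_\lambda$. This subgroup and $\psi_\lambda$ are stabilised by a subgroup $C_\lambda\cong\prod_i\mathrm{GU}_{m_i}(q)$.
* $\Gamma_{(p)}$ is the Gelfand–Graev character. It contains exactly one unipotent character, with multiplicity one, and $\langle\Gamma_{(p)},R_T(\eta)\rangle=\pm1$ for all $T,\eta$.

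**(U4)** ([BR, §8]; see [Du, Proposition 1.5].) For $w$ in the Weyl group, put $\Pi_w=\sum_{\eta\in\operatorname{Irr}(T_w)}R_{T_w}(\eta)$. This is a virtual projective character. If $\phi$ is an irreducible Brauer character and $\langle\Pi_v,\phi\rangle=0$ for all $v<w$ in the Bruhat order, then $(-1)^{l(w)}\langle\Pi_w,\phi\rangle\ge0$.

The next lemma follows the method of Dudas [Du].

**Lemma 2.** *There is exactly one unipotent Brauer character $\varphi$ with $\langle\Gamma_{(p)},\varphi\rangle\ne0$, and it satisfies $\varphi(1)_p=p$.*

*Proof.* By (U2), each projective indecomposable character in a unipotent block has a unipotent constituent. So (U3) gives existence and uniqueness.

The torus $T_{w_0}$ of the longest element is $(C_{q+1})^p$, and $w_0$ is alone in its $F$-conjugacy class. Choose a character $\eta$ of $T_{w_0}$ of $p$-power order whose $p$ components are distinct. Then $\chi=\pm R_{T_{w_0}}(\eta)$ is irreducible and lies in a unipotent block. Moreover, $\chi^\circ=\pm R_{T_{w_0}}(1)^\circ$, and
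$$\chi(1)=(q+1)^{-p}\prod_{i=1}^p\bigl(q^i-(-1)^i\bigr)$$
has $p$-part $p$. By orthogonality, $\langle\Pi_w,\chi\rangle=0$ for $w\ne w_0$.

We claim that $\langle\Pi_w,\phi\rangle=0$ for all $w\neq w_0$ and all constituents $\phi$ of $\chi^\circ$. Otherwise take a shortest $w$ for which this fails. By (U4), the numbers $(-1)^{l(w)}\langle\Pi_w,\phi\rangle$ are all non-negative, and one is positive. This contradicts $\langle\Pi_w,\chi\rangle=0$.

By (U2), each constituent $\phi$ is a combination of the $R_T(1)^\circ$. The claim and orthogonality show that only $T=T_{w_0}$ occurs. So $\chi^\circ$ is a multiple of a single $\phi$. Since $\langle\Gamma_{(p)},\chi\rangle=1$, we get $\chi^\circ=\varphi$. ∎

*Proof of Proposition 1.* Suppose first that there is some $z\in Z(\Delta)\setminus Z(L)$. The map $\omega\mapsto\omega^{-q}$ permutes the eigenvalues of $z$ in orbits of $p$-power length. An orbit of length $p$ would give $1=\det z=\omega^{(q^p+1)/(q+1)}$. The exponent has $p$-part $p$, so $\omega^p=1$ and $\omega^{-q}=\omega$, a contradiction.

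Hence the natural module is the orthogonal sum of at least two eigenspaces of $z$. Taking scalars on these eigenspaces shows that $q+1$ divides $|Z(C_L(z))|$. By (F4) and (F2), $|R|\ge|Z(\Delta)|\ge p^a$.

In the remaining case $Z(\Delta)\le Z(L)$, so $\Delta$ is non-abelian. Let $\widetilde V$ be a simple $k\widetilde L$-module lying over $V$, with Brauer character $\varphi$. The centraliser of a non-central semisimple element of $\widetilde L$ is a product of linear and unitary groups of degree less than $p$. It therefore has abelian Sylow $p$-subgroups. By (U1) and (F3), we may assume that $\varphi$ is unipotent. Note that (F1) applies to $\widetilde V|_L$ with $u=|R|$.

We show that $\langle\Gamma_\lambda,\varphi\rangle=1$ for some $\lambda$. The unitriangular matrix in (U3) is a product $XY$ of square non-negative integer matrices. Here $X=(\langle\Gamma_\lambda,\phi\rangle)$, and $Y$ is the transposed decomposition matrix of the unipotent characters. For each $i$ there is a $\phi_i$ with $X_{i\phi_i}=Y_{\phi_i i}=1$. If $\phi_i=\phi_j$ with $i\neq j$, then both $(XY)_{ij}$ and $(XY)_{ji}$ are positive, which is impossible. So every unipotent Brauer character is some $\phi_i$, as required.

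If $\lambda=(p)$, then Lemma 2 and (F1) give $|R|\ge|L|_p/p\ge p^a$.

If $\lambda\ne(p)$, then $C_\lambda$ contains $(C_{q+1})^2$, so $|C_\lambda\cap L|_p\ge p^a$. The $\psi_\lambda$-eigenspace of $\widetilde V$ is a direct summand of $\widetilde V|_{C_\lambda}$, and its dimension is a power of $q$. Again (F1) gives $|R|\ge p^a$. ∎

## 5. Quasi-simple groups

**Lemma 3.** *Let $D$ be a $p$-group with $C_D(Q)\le Q\le D$. Every abelian normal subgroup $A$ of $D$ has rank at most $|Q|\log_p|Q|$.*

*Proof.* The socle of the $\mathbb F_pQ$-module $\Omega_1(A)$ lies in $C_D(Q)\le Q$. So this module embeds in a free module of rank $\log_p|Q|$. ∎

**Lemma 4.** *In the notation of §1, suppose that $p$ is good for $\mathbf G$ and does not divide $\delta\,|Z(\mathbf G^F)|$. If $z\in\mathbf G^F$ has order $p$, then $Z(C_{\mathbf G^F}(z))$ contains an element of order $p^a=\operatorname{lev}(S)$.*

*Proof.* The group $C_{\mathbf G}(z)$ is connected because $\mathbf G$ is simply connected. It is a Levi subgroup because $p$ is good [CE, Proposition 13.16]. Its centre $\mathbf Z$ therefore equals $Z(\mathbf G)\mathbf Z^\circ$.

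The map $g\mapsto g^{-1}F(g)$ is bijective on the Sylow $p$-subgroup of $Z(\mathbf G)$, hence also on that of the quotient $\mathbf Z/\mathbf Z^\circ$. So $z$ lies in the torus $\mathbf Z^\circ$. Choose $y\in\mathbf Z^\circ$ with $y^{p^{a-1}}=z$.

Put $m=\delta(p-1)$. Then $F^m$ is a split Frobenius map over a field of order $\equiv1\pmod{p^a}$. It therefore fixes all elements of order dividing $p^a$ in an $F^m$-split maximal torus $\mathbf T$. The element $z$ is $\mathbf G$-conjugate to such an element. Since its centraliser is connected, the two are conjugate under $\mathbf G^{F^m}$.

We may thus assume that $z\in\mathbf T$. Then $\mathbf Z\le\mathbf T$, so $F^m(y)=y$. The product $\prod_{i=0}^{m-1}F^i(y)$ lies in $\mathbf Z^F$. Its $p^{a-1}$-th power is $z^m$, which has order $p$. ∎

**Proposition 5.** *Let $L$ be quasi-simple, and put $S=L/Z(L)$. Suppose a simple $kL$-module with vertex $R$ lies in a block with non-central defect group $\Delta$. Then $|\Delta|$ and $|\operatorname{Out}(S)|_p$ are bounded in terms of $p$, $|R|$ and $\Lambda(L)$.*

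*Proof.* We may discard finitely many groups. We discard the covers of the sporadic groups, of the Tits group, and of the groups with exceptional multipliers or exceptional isomorphisms.

*Alternating groups.* Here $\Delta$ is isomorphic to a Sylow $p$-subgroup of some $\mathfrak S_{pw}$ [JK, Ca]. It has an elementary abelian normal subgroup of rank $w$, so Lemma 3 bounds $w$. Also $|\operatorname{Out}(S)|_p=1$.

*Lie type in characteristic $p$.* Here $\Delta$ is a Sylow subgroup [CE, Theorem 6.18]. The order of $Z(\Delta)$ tends to infinity with the field size, so (F2) bounds the field size. In a classical group, the centres of the unipotent radicals of suitable maximal parabolic subgroups are abelian normal subgroups of $\Delta$ whose rank tends to infinity with the Lie rank. So Lemma 3 bounds the Lie rank, and $|L|$ is bounded.

*Lie type in characteristic $r\ne p$.* Write $L=\mathbf G^F/Z$ and $p^a=\operatorname{lev}(S)$. We first bound $p^a$. A good odd prime divides $|Z(\mathbf G^F)|$ only in type $A$, so the following cases are exhaustive.

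| Case | Bound | Reason |
|---|---|---|
| $p$ good and $p\nmid\delta\lvert Z(\mathbf G^F)\rvert$ | $p^a\le\lvert R\rvert$ | Lemma 4 with $z\in Z(\Delta)$, then (F4) and (F2) |
| $p$ bad, or $p=\delta$ | $p^a\le\Lambda(L)$ | $S$ is critical |
| $S=\mathrm{PSL}_n(q)$, $p\mid(n,q-1)$ | $p^a\le\Lambda(L)$ | $\mathrm{PSL}_p(q)$ is a section |
| $S=\mathrm{PSU}_n(q)$, $p\mid(n,q+1)$, $n\ge2p$ | $p^a\le\Lambda(L)$ | $\mathrm{PSL}_p(q^2)$ is a section |
| $S=\mathrm{PSU}_p(q)$, $p\mid q+1$ | $p^a\le p\lvert R\rvert$ | Proposition 1 and (F3) |

Write $q_0=r^e$. Then $|\operatorname{Out}(S)|$ divides $6e\,|Z(\mathbf G^F)|$. Both $e_p$ and $|Z(\mathbf G^F)|_p$ are at most $p^a$, so $|\operatorname{Out}(S)|_p$ is bounded. By (F3), we may now also assume that $L=\mathbf G^F$.

The group $L$ embeds in the split group over the field of order $q_0^{p-1}$. Hence $|L|_p\le p^{a\operatorname{rk}\mathbf G}|W(\mathbf G)|_p$, which bounds $|\Delta|$ for the exceptional types.

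For the classical types, let $\mathsf V$ be the natural module and let $I$ be its full linear or isometry group. Let $\Omega\trianglelefteq I$ be the image of $L$. Then $|I:\Omega|_p\le p^a$. The kernel of $L\to\Omega$ is central of order at most $2$, so we identify $p$-subgroups of $L$ with their images.

Let $A$ be a maximal abelian normal subgroup of $\Delta$. Decompose $\mathsf V$ into its $A$-homogeneous components. If there is a form, merge each totally isotropic component with the component paired to it. This gives a decomposition $\mathsf V=\bigoplus_i\mathsf V_i$, orthogonal if there is a form, whose summands are permuted by $N_L(A)$.

The group $A_i$ induced by $A$ on $\mathsf V_i$ is cyclic. The product $\hat A=\prod_iA_i$ is a $p$-subgroup of $I$ that centralises $A$ and is normalised by $N_L(A)$. Applying (F4) to $N_L(A)$ gives $\hat A\cap\Omega\le\Delta$. Hence, by (F2),
$$|C_{\hat A}(R)|\le p^a|C_\Delta(R)|\le p^a|R|.$$

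Choose $i$ with $|A_i|=\exp A$, and let $R_i$ be the stabiliser of $\mathsf V_i$ in $R$. Then $C_{\hat A}(R)$ contains a diagonally embedded copy of $C_{A_i}(R_i)$. Since $A_i$ is cyclic and $p$ is odd, $|C_{A_i}(R_i)|\ge|A_i|/|R_i|$. Therefore $\exp A\le p^a|R|^2$.

With Lemma 3 this bounds $|A|$. Since $\Delta/A$ embeds in $\operatorname{Aut}(A)$, it also bounds $|\Delta|$. ∎

## 6. Proof of Theorem B

A reduction of Puig's question to quasi-simple groups is due to Zhang [Z]. We need one that keeps track of $\Lambda$, so we give the argument in full.

Let $f(u,c)$ be the supremum of $|D|$ over all simple modules $M$ of finite groups $G$ with $|Q|\le u$ and $\Lambda(G)\le c$. We prove that it is finite by induction on $u$. By (F2), $f(1,c)=1$.

Fix a value of $|D|$ that occurs. Choose a pair $(G,M)$ realising it with $|G:O_{p'}(Z(G))|$ minimal, and let $B$ be the block of $M$.

**Step 1.** *Every block of a normal subgroup that is covered by $B$ is $G$-stable.*

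Otherwise the Fong–Reynolds correspondence replaces $M$ by a simple module of the stabiliser, with the same vertex and defect group. The stabiliser is proper and contains $Z(G)$, which contradicts minimality.

**Step 2.** *If $N\trianglelefteq G$ and $D\cap N=1$, then $N\le Z(G)$.*

Suppose not. We may enlarge $N$ so that it contains $O_{p'}(Z(G))$. By Step 1 and (F3), $B$ covers a $G$-stable block $b$ of $N$ of defect zero. Let $X$ be the simple module of $b$.

By Clifford theory [L, §6.8], $X$ extends to a projective representation of $G$, and there is a central extension $G_1$ of $G/N$ by a cyclic $p'$-group with the following property. The functor $Y\mapsto X\otimes Y$ is an equivalence from the modules of a block $B_1$ of $G_1$ to the modules of $B$.

For $N\le H\le G$, let $H_1$ be the preimage of $H/N$ in $G_1$. Then
$$\operatorname{End}_H(X\otimes Y)=1\otimes\operatorname{End}_{H_1}(Y),$$
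compatibly with relative traces. By Higman's criterion, $X\otimes Y$ is relatively $H$-projective if and only if $Y$ is relatively $H_1$-projective.

All vertices of modules in $B$ meet $N$ trivially. It follows that the equivalence preserves the orders of vertices. It therefore preserves the order of the defect group, which is the largest order of a vertex of an indecomposable module in the block.

The non-abelian simple sections of $G_1$ are sections of $G$, so $\Lambda(G_1)\le c$. Finally,
$$|G_1:O_{p'}(Z(G_1))|\le|G:N|<|G:O_{p'}(Z(G))|,$$
which contradicts minimality.

**Step 3.** *The case $O_p(G)\neq1$.*

Put $Z=Z(O_p(G))$ and $C=C_G(Z)$. Since $Z$ acts trivially on $M$, (F1) gives $|Z|\le u$. Hence $|G:C|\le u!$.

A simple summand of $M|_C$ has vertex of order at most $u$, and its block has defect groups of order $|D\cap C|$. Passing to $C/Z$ divides both orders by $|Z|>1$. Therefore
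$$|D|\le u\cdot u!\cdot f(u-1,c).$$

**Step 4.** *The case $O_p(G)=1$.*

The Fitting subgroup is now a $p'$-group, so it is central by Step 2. Let $K=L_1\cdots L_s$ be the product of the components of $G$. The generalised Fitting subgroup contains its centraliser, so $C_G(K)$ is a $p'$-group. Hence $D/(D\cap K)$ embeds in $\operatorname{Out}(K)$.

The block of $K$ covered by $B$ is $G$-stable. It covers a unique block $b_i$ of each $L_i$, and $G$ permutes the $b_i$. The group $\Delta_i=D\cap L_i$ is a defect group of $b_i$. Since $Z(K)$ is a $p'$-group,
$$D\cap K=\Delta_1\times\dots\times\Delta_s .$$

If some $\Delta_i$ were trivial, the product of the $G$-conjugates of $L_i$ would contradict Step 2. So each $\Delta_i$ is non-trivial, and hence non-central in $L_i$. The abelian normal subgroup $Z(D\cap K)$ of $D$ then has rank at least $s$. Lemma 3 gives $s\le u\log_pu$.

The restriction $M|_{L_i}$ is semisimple. Its simple summands lie in $b_i$ and have vertices of order at most $u$. By Proposition 5, $|\Delta_i|$ and $|\operatorname{Out}(L_i/Z(L_i))|_p$ are bounded in terms of $p$, $u$ and $c$. The same is then true of $|D|$, because
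$$|D|\le s!\prod_{i=1}^s|\Delta_i|\cdot|\operatorname{Out}(L_i/Z(L_i))|_p .$$

Thus $f(u,c)$ is finite, and Theorem B is proved. ∎

*Proof of Corollary C.* For $p\ge7$, the critical groups are exactly the groups $\mathrm{PSL}_p(q)$ with $p\mid q-1$. If their levels are bounded in $\mathcal X$, then $\Lambda$ is bounded on $\mathcal X$, and Theorem B gives the bound. Otherwise Theorem A gives simple modules for groups in $\mathcal X$ with vertex $C_p\times C_p$ and defect groups of unbounded order. ∎
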